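# The optimal cost of controlling Navier–Stokes flows near a trajectory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes equations, linearized about any bounded time-dependent flow, are null controllable from any open set at the optimal cost $e^{C/T}$. For Lipschitz flows and viscosity $\nu$ the cost is at most $e^{C/(\nu T)}$, which is optimal in both parameters. We deduce local exact controllability of the nonlinear equations with the same bounds. The proof uses the energy inequality in place of boundary conditions. It therefore covers mixed boundary conditions and $C^{1,\alpha}$ domains and, at a larger cost, $C^1$ domains and domains with wide corners.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded, open and connected, and let $\omega\subset\Omega$ be open and nonempty. Unlabelled norms are $L^2$ norms. Consider the linearization about a flow $\bar y(t,x)$:
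$$
\partial_ty-\nu\Delta y+\operatorname{div}(\bar y\otimes y+y\otimes\bar y)+\nabla p=1_\omega f,\qquad \operatorname{div}y=0. \tag{1}
$$
Its *cost* is the least $\Theta$ such that every initial state can be steered to $y(T)=0$ with $\|f\|\le\Theta\|y(0)\|$.

For the heat equation with bounded lower-order terms, the cost is at most $e^{C/T}$ for small $T$ [FI, FZ]. We ask whether the same is true for (1).

### Previous results

- The global Carleman estimates of Imanuvilov [I] and of Fernández-Cara, Guerrero, Imanuvilov and Puel [FGIP] treat time-dependent flows with no-slip conditions. They give $e^{C/T^8}$ and $e^{C/T^4}$ respectively; see the account in [CFS]. A vorticity approach appears in [IPY], and Navier conditions are treated in [G].
- Chaves-Silva [C] asked whether the Stokes and heat costs have the same order. He identified the pressure as the obstruction in the Carleman method.
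- Chaves-Silva and Lebeau [CL] obtained $e^{C/T}$ for $\bar y=0$ from a spectral inequality. This was extended to controls with $n-1$ components [CFS] and to the two-dimensional nonlinear equations near rest [X].
- Buffe and Gagnon [BG] proved a spectral inequality and a cost bound for a laminar flow in a two-dimensional channel. Bárcena-Petisco [BP] studied $\nu\to0$ for a Stokes problem with transport in a square or cube with slip conditions.

The spectral arguments concern time-independent operators, and the results for general domains require a boundary of class at least $C^2$. To my knowledge, $e^{C/T^4}$ has remained the best bound for general flows, even for smooth flows in smooth domains.

### New results

We assume one of the following conditions. Each defines $a\in[1,2)$, and we put $k=a/(2-a)$.

**(G1)** $\Omega$ is a $C^{1,\alpha}$ domain, $0<\alpha<1$, or a finite union of such domains. Then $a=k=1$.

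**(G2)** Every point of $\Omega$ is the vertex of a congruent copy, contained in $\Omega$, of a fixed cone $\{x_1>b|x|,\ |x|<h\}$. Here $0<b<1$, and for some $\beta\in(1,2)$,
$$
(\beta-1-2b^\beta)(1-b^\beta)^2>2b^{\beta+2}(1-b^2). \tag{2}
$$
Then $a$ is any number in $(\beta,2)$.

At $\beta=2$, inequality (2) reduces to $b^2<1/3$. So (G2) holds whenever the cones have full aperture greater than $2\arccos(1/\sqrt3)\approx109.5^\circ$. For fixed $\beta$, (2) holds for all small $b$. Thus a $C^1$ domain admits every $k>1$.

**Theorem 1 (observability without boundary conditions).** Let $\kappa>0$, $M\ge1$ and $0<\nu,T\le1$. Suppose that $u\in C([0,T];L^2(\Omega)^n)\cap L^2(0,T;H^1(\Omega)^n)$ satisfies, in distributions,
$$
\partial_tu+V\cdot\nabla u-\nu\Delta u+\nabla p=F,\qquad\operatorname{div}u=0, \tag{3}
$$
$$
\frac{d}{dt}\|u\|^2+\kappa\nu\|\nabla u\|^2\le M\|u\|^2, \tag{4}
$$
where
$$
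\operatorname{div}V=0,\qquad |V|+|\nabla V|+|\partial_tV|\le M,\qquad |F|\le M(|u|+\nu|\nabla u|).
$$
Then
$$
\|u(T)\|\le \exp\big(C(\nu T)^{-k}\big)\,\|u\|_{L^2((0,T)\times\omega)},
$$
where $C$ depends only on $\Omega,\omega,k,\kappa,M$.

For the control results, let $0<T\le1$ and assume one of the following.

**(A)** $\nu=1$ and $\|\bar y\|_{L^\infty((0,T)\times\Omega)}\le M$.

**(B)** $0<\nu\le1$, $\operatorname{div}\bar y=0$ and $\|\bar y\|_{W^{1,\infty}((0,T)\times\Omega)}\le M$.

We impose boundary conditions variationally. Let $\mathcal D$ be the smooth, compactly supported, divergence-free fields in $\Omega$. Let $\mathcal V\supset\mathcal D$ be a closed space of divergence-free fields in $H^1(\Omega)^n$, and let $H$ be its $L^2$ closure. Let $\mathfrak b(t;\cdot,\cdot)$ be a bounded measurable family of bilinear forms on $\mathcal V$ such that
$$
\begin{aligned}
\mathfrak b(t;y,v)&=\int_\Omega(\nu\nabla y-\bar y\otimes y-y\otimes\bar y):\nabla v\quad\text{if }y\in\mathcal D\text{ or }v\in\mathcal D,\\
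2\mathfrak b(t;v,v)&\ge\kappa\nu\|\nabla v\|^2-M\|v\|^2 .
\end{aligned}\tag{5}
$$
System (1) then means $\langle y',v\rangle+\mathfrak b(t;y,v)=\int_\omega f\cdot v$ for all $v\in\mathcal V$. After enlarging $M$, this covers the following cases.

- *No-slip conditions.* Here $\mathcal V$ is the closure of $\mathcal D$, and $\mathfrak b$ is the integral in (5). The lower bound follows from Cauchy–Schwarz under (A), and from integration by parts under (B).
- *Mixed conditions.* Assume (A) and that $\Omega$ is also Lipschitz. Impose $v=0$ on one Borel subset of $\partial\Omega$, zero normal component on another, and nothing on the rest. One may replace $\nabla y$ by $\nabla y+\nabla y^T$, and add $\int_{\partial\Omega}Jy\cdot v$ for any bounded matrix $J(t,x)$. Korn's inequality and the trace inequality give (5). This allows arbitrary mixtures of no-slip, Navier and outflow conditions.

**Theorem 2.** Under these assumptions, (1) is null controllable in $H$ with cost at most $\exp(C(\nu T)^{-k})$, with $C$ as in Theorem 1. In particular, under (G1) the cost is at most $e^{C/(\nu T)}$.

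**Theorem 3.** Let $n\in\{2,3\}$ and impose no-slip conditions. Let $\bar y\in L^2(0,T;\mathcal V)\cap C([0,T];H)$ satisfy (A) or (B) and solve the Navier–Stokes equations with viscosity $\nu$ and force $f_0$. There is $C=C(\Omega,\omega,k,M)$ with the following property. If $y_0\in H$ and
$$\|y_0-\bar y(0)\|\le\exp\big(-C(\nu T)^{-k}\big),$$
then there are a control $f$ and a weak solution $y\in L^2(0,T;\mathcal V)\cap C_w([0,T];H)$ with force $f_0+1_\omega f$ such that
$$
y(0)=y_0,\qquad y(T)=\bar y(T),\qquad \|f\|\le\exp\big(C(\nu T)^{-k}\big)\|y_0-\bar y(0)\|.
$$

Section 6 shows that the order $1/(\nu T)$ cannot be improved, and that Theorem 1 fails in acute sectors. We do not claim that the exponents under (G2) are optimal. Convex right-angle corners are not covered.

### Method

Our Carleman estimate resembles the one used by Bellassoued, Imanuvilov and Yamamoto [BIY] for the lateral Cauchy problem. They apply an $H^{-1}$ elliptic Carleman estimate on each time slice and couple it to a parabolic estimate with the same weight, which is regular in time. The resulting estimate tolerates cutoffs. We follow them in using a time-regular weight, and apply a similar coupling to velocity and vorticity, the unknowns used in [IPY, CL].

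The new step is to cut off at distance $\delta$ from the boundary, using a weight convexified at that scale. The cutoff error is then bounded by $\delta^2\|\nabla u\|^2$, with no loss of any power of $\delta$. The energy inequality absorbs this error. No estimate of the pressure is needed.

## 2. A Carleman estimate at variable scales

### Normalization

Replace $u$ by $e^{-(M+\kappa)t/(2\nu)}u(t/\nu)$ and $V$ by $\nu^{-1}V(t/\nu)$, and enlarge $M$. On $(0,T')$, where $T'=\nu T$, equation (3) holds with viscosity $1$, and
$$
\frac d{dt}\|u\|^2+\kappa\|u\|_{H^1}^2\le0. \tag{6}
$$
For every $0<\delta\le\nu$,
$$
|V|+|\nabla V|\le M\delta^{-1},\qquad|\partial_tV|\le M\delta^{-2},\qquad|F|\le M(\delta^{-1}|u|+|\nabla u|). \tag{7}
$$
It suffices to prove observability on $(0,T')$ with constant $\exp(C(T')^{-k})$. We keep this normalization through Section 4.

The vorticity $W_{ij}=\partial_ju_i-\partial_iu_j$ satisfies
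$$
\begin{aligned}
(\partial_t+V\cdot\nabla-\Delta)W_{ij}&=\partial_jF_i-\partial_iF_j-\operatorname{div}(u_i\partial_jV-u_j\partial_iV),\\
\Delta u_i&=\sum_j\partial_jW_{ij}.
\end{aligned}\tag{8}
$$
For $w\in L^2$, the expression $V\cdot\nabla w$ means $\operatorname{div}(Vw)$.

### Admissible weights

Let $Q=I\times U$, where $I\subset(0,T')$ is an open interval and $U\Subset\Omega$ is open. Let $\Phi(x),q(x),\sigma(x)$ be smooth near $\overline U$, let $r(x)>0$, and let $\theta(t)$ be smooth on $\overline I$. Put
$$\tau=|\nabla\Phi|,\qquad \Psi=\Phi+\theta.$$
Assume that, for constants $B,K\ge1$, the following hold on $Q$.

**(W1)** $\nabla^2\Phi+\sigma\,\mathrm{Id}\ge0$ and $\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\sigma\tau^2\ge2q\tau^3$.

**(W2)** $1\le q\le B/r$, and
$$
|\nabla^2\Phi|+|\sigma|\le Bq\tau,\qquad|\Delta^2\Phi|+|\Delta\sigma|\le \frac{B\tau}{r^3},\qquad
\frac{|\nabla^j\tau|}{\tau}+\frac{|\nabla^jq|}{q}\le \frac B{r^{j}}\quad(j=1,2).
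$$

**(W3)** $\tau\ge K/\delta$, $\ q\tau r^2\ge K$, $\ |\theta'|\le\delta^{-2}$ and $|\theta''|\le q\tau^3/K$.

**(W4)** There is $\zeta\in C_c^\infty(Q;[0,1])$, equal to $1$ on an open set $X$, with $|\nabla\zeta|\le\tau$ and $|\partial_t\zeta|+|\Delta\zeta|\le\tau^2$.

These imply
$$
(\tau r)^{-1}\le B/K,\qquad q/\tau\le B^2/K. \tag{9}
$$
In this section $K\ge K_0(n,B,M)$ is large, so $q\le\tau$. Constants $C$ depend **only on $n$**, while constants in $O(\cdot)$ may also depend on $B$ and $M$. Write
$$
[v]=\tau|v|+|\nabla v|,\qquad\|v\|_{\Psi,Z}=\|e^\Psi v\|_{L^2(Z)}.
$$
We treat the elliptic and parabolic operators together. Let $P=D-\Delta$, where $D=0$ or $D=\partial_t+V\cdot\nabla$. Let $m=1$ or $m=(q\tau)^{1/2}$.

**Lemma 4.** If $v$ has compact support in $Q$ and $v,\nabla v,Pv\in L^2$, then
$$
\|m(q\tau)^{1/2}[v]\|_{\Psi,Q}\le C\|mPv\|_{\Psi,Q}.
$$

*Proof.* By mollification we may assume that $v$ is smooth. First take $m=1$. With $w=e^\Psi v$ we have $e^\Psi Pv=\mathsf Sw+\mathsf Aw$, where
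$$
\mathsf S=-\Delta-\tau^2-D\Psi,\qquad\mathsf A=D+2\nabla\Phi\cdot\nabla+\Delta\Phi .
$$
Integration by parts gives
$$
\begin{aligned}
2(\mathsf Sw,\mathsf Aw)={}&\iint(4\nabla^2\Phi+2\nabla V)(\nabla w,\nabla w)\\
&+\iint\big\{4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi+D(\tau^2)+(D+2\nabla\Phi\cdot\nabla)D\Psi\big\}w^2,
\end{aligned}
$$
where $V$ is omitted if $D=0$. With $\sigma_1=\sigma+q\tau$ we also have
$$
\begin{aligned}
\|\mathsf Sw\|^2&\ge4(\mathsf Sw,\sigma_1w)-4\|\sigma_1w\|^2\\
&=\iint4\sigma_1|\nabla w|^2-\big\{4\sigma_1\tau^2+4\sigma_1D\Psi+2\Delta\sigma_1+4\sigma_1^2\big\}w^2 .
\end{aligned}
$$
Add these two relations. By (W1), the main terms satisfy
$$
4(\nabla^2\Phi+\sigma_1\mathrm{Id})\ge4q\tau\,\mathrm{Id},\qquad 4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-4\sigma_1\tau^2\ge4q\tau^3.
$$
By (7), (9), (W2) and (W3), we have $\sigma_1=O(q\tau)$ and
$$
|V|+|\nabla V|=O(\tau/K),\qquad D\Psi=O(\tau^2/K),\qquad\nabla D\Psi=O(q\tau^2/K),
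$$
$$
|\partial_tD\Psi|+|D(\tau^2)|+|\Delta^2\Phi|+|\Delta\sigma_1|+\sigma_1^2=O(q\tau^3/K).
$$
All remaining terms are therefore $O(K^{-1})(q\tau|\nabla w|^2+q\tau^3w^2)$. Since $e^\Psi[v]\le2[w]$, the case $m=1$ follows.

For $m=(q\tau)^{1/2}$, apply this case to $mv$. We have $\nabla^jm=O(mr^{-j})$ for $j=1,2$. Hence $m[v]\le2[mv]$, and
$$
P(mv)-mPv=O(mr^{-1}[v])=O(K^{-1/2})\,m(q\tau)^{1/2}[v].
$$
This error is absorbed for large $K$. ∎

**Lemma 5.** If $w,f\in L^2(Q)$ and $Pw=\operatorname{div}f$ in $Q$, then
$$
\|m(q\tau)^{1/2}[w]\|_{\Psi,X}\le C\|m\tau f\|_{\Psi,Q}+C\|m\tau^2w\|_{\Psi,Q\setminus X}.
$$

*Proof.* Put $g=m\tau e^\Psi$. For large $K$, we have $|\nabla g|\le2\tau g$ and $|Dg|\le\tau^2g$.

Let $w_1\in L^2(I;H_0^1(U))$ solve
$$Pw_1+10\tau^2w_1=\operatorname{div}f.$$
If $D=0$, solve on each time slice. Otherwise take zero initial data. Testing with $g^2w_1$ gives
$$
\tfrac12\|g\nabla w_1\|^2+\|\tau gw_1\|^2\le\|gf\|\big(\|g\nabla w_1\|+4\|\tau gw_1\|\big).
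$$
Hence
$$
\|g[w_1]\|\le C\|gf\|. \tag{10}
$$

The function $w_2=w-w_1$ solves $Pw_2=10\tau^2w_1$. By interior regularity, $\nabla w_2$, $\nabla^2w_2$ and $Dw_2$ are locally in $L^2$. The function $\xi=\zeta(1-\zeta)$ vanishes on $X$. Testing with $\xi^2g^2w_2$ gives
$$
\|\xi g\nabla w_2\|\le C\|\tau gw_2\|_{L^2(Q\setminus X)}+C\|\tau gw_1\|. \tag{11}
$$
Let $\chi=3\zeta^2-2\zeta^3$. Then $\chi=1$ on $X$ and $\nabla\chi=6\xi\nabla\zeta$, so
$$
|P(\chi w_2)|\le C\big(\tau^2|w_1|+1_{Q\setminus X}\,\tau^2|w_2|+\tau\xi|\nabla w_2|\big).
$$
Lemma 4 applied to $\chi w_2$, together with (10) and (11), bounds the contribution of $w_2$. The contribution of $w_1$ is bounded by (10), because $q\le\tau$. ∎

**Proposition 6.** There is $q_0=q_0(n,M)\ge1$ such that, if also $q\ge q_0$, then
$$
\|q\tau[u]\|_{\Psi,X}\le C\|\tau^2[u]\|_{\Psi,Q\setminus X}. \tag{12}
$$

*Proof.* The first right-hand side in (8) is the divergence of a field bounded by $CM[u]$. Lemma 5 with $m=1$ gives
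$$
\|q^{1/2}\tau^{3/2}W\|_{\Psi,Q}\le CM\|\tau[u]\|_{\Psi,Q}+C\|\tau^2W\|_{\Psi,Q\setminus X}.
$$
Here we used $q\le\tau$ to include $Q\setminus X$ on the left. Next apply Lemma 5 to the second equation in (8), with $D=0$ and $m=(q\tau)^{1/2}$:
$$
\|q\tau[u]\|_{\Psi,X}\le C\|q^{1/2}\tau^{3/2}W\|_{\Psi,Q}+C\|\tau^3u\|_{\Psi,Q\setminus X}.
$$
Combine the two estimates and take $q_0$ to be a large multiple of $M$. The part of $CM\|\tau[u]\|_{\Psi,Q}$ over $X$ is absorbed. On $Q\setminus X$, use $M\le q\le\tau$. ∎

## 3. Stability up to the boundary

Put $\Lambda=\delta^{-a}$. Let $I\subset(0,T')$ have length at least $\delta$. Then $\delta\le\nu$, so (7) holds. Let $I_0$ be the middle half of $I$, and suppose that
$$
\theta\le0,\qquad|\theta'|\le\delta^{-2},\qquad|\theta''|\le\delta^{a-4}\quad\text{on }I. \tag{13}
$$
For $Z\subset\Omega$ define
$$
E_0(Z)=\iint_{I\times Z}e^{2\theta}|u|^2,\qquad E_1(Z)=\delta^2\iint_{I\times Z}e^{2\theta}|\nabla u|^2,\qquad E=E_0+E_1.
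$$
Finally, set
$$
N=\|u\|_{L^2(I;H^1(\Omega))},\qquad\mathcal R=N\|u\|_{L^2(I\times\omega)}+N^2\sup_{I\setminus I_0}e^{2\theta}.
$$

**Proposition 7.** There are $C_0,\delta_0>0$, depending only on $\Omega,\omega,a,M$, such that for $\delta\le\delta_0$,
$$
E_0(\Omega)\le C_0E_1(\Omega)+e^{C_0\Lambda}\mathcal R. \tag{14}
$$

*Proof.* Throughout, $\delta$ is small and constants are independent of $\delta,\nu,I,\theta,u$. Powers of $\delta^{-1}$ are bounded by $e^{C\Lambda}$.

We apply Proposition 6 with $X=I_0\times U_0$ and $\zeta=\eta(t)\zeta_0(x)$. Here $\eta\in C_c^\infty(I;[0,1])$ equals $1$ on $I_0$ and satisfies $|\eta'|\le C/\delta$. All our weights satisfy $0\le\Phi\le C\Lambda$. Consequently, every weighted integral over $I\setminus I_0$ is at most $e^{C\Lambda}\mathcal R$.

Fix a smooth $\eta_1:\mathbb R\to[0,1]$ that vanishes on $(-\infty,4/3]$ and equals $1$ on $[5/3,\infty)$.

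**Step 1: the interior.** We show that for every compact $Z\subset\Omega$ and every $A\ge1$,
$$
E(Z)\le e^{-A\Lambda}E(\Omega)+e^{C\Lambda}\mathcal R, \tag{15}
$$
where $C$ and the threshold for $\delta$ depend on $Z$ and $A$.

Fix balls $\omega_1\Subset\omega_2\Subset\omega_3\Subset\omega$. Caccioppoli's inequality for the first equation in (8) gives $\|\nabla W\|_{L^2(I_0\times\omega_3)}\le CN/\delta$. The second equation then gives $\|u\|_{L^2(I_0;H^2(\omega_2))}\le CN/\delta$. By interpolation,
$$
\|u\|^2_{L^2(I_0;H^1(\omega_2))}\le C\delta^{-1}N\|u\|_{L^2(I\times\omega)}.
$$
Thus $E(\omega_2)\le e^{C\Lambda}\mathcal R$.

Choose a smooth connected open set $\Omega'\Subset\Omega$ containing $Z\cup\overline{\omega_2}$. By the lemma of Fursikov and Imanuvilov ([FI]; see [Co, Lemma 2.68]), there is $\psi\in C^\infty(\overline{\Omega'})$ that is positive in $\Omega'$, vanishes on $\partial\Omega'$, and has no critical point in $\overline{\Omega'}\setminus\omega_1$. Choose $c>0$ with $\psi\ge2c$ on $Z$. Set
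$$
U=\Omega'\setminus\overline{\omega_1},\qquad U_0=\{\psi>c\}\setminus\overline{\omega_2},
$$
$$
\Phi=s\Lambda e^{\lambda\psi},\qquad\sigma=\lambda\Phi\max|\nabla^2\psi|,\qquad q=q_0,\qquad r=1 .
$$
Then $\nabla^2\Phi+\sigma\,\mathrm{Id}\ge0$, and
$$
\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\sigma\tau^2\ge\tau^3\Big(\lambda|\nabla\psi|-\frac{2\max|\nabla^2\psi|}{|\nabla\psi|}\Big).
$$
Fix $\lambda$ so large that (W1) holds. Condition (W2) holds with $B$ independent of $s$ and $\delta$. Since $\tau\simeq s\delta^{-a}$ and $3a\ge4-a$, (W3) holds for large $s$. So does (W4), with a fixed cutoff $\zeta_0$.

A point of $Q\setminus X$ has $t\notin I_0$, or $x\in\overline{\omega_2}$, or $\psi(x)\le c$. Hence (12) yields
$$
E(Z)\le\delta^{-C}\exp\big(-2s\Lambda(e^{2\lambda c}-e^{\lambda c})\big)E(\Omega)+e^{C\Lambda}\mathcal R .
$$
Taking $s$ large proves (15).

**Step 2: the boundary layer under (G1).** Here $\Lambda=1/\delta$. Let $\Omega_*$ be one of the $C^{1,\alpha}$ domains forming $\Omega$, and let $d=\operatorname{dist}(\cdot,\partial\Omega_*)$. In an inner collar of $\partial\Omega_*$ there is a smooth function $\rho$ with
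$$
\rho\simeq d,\qquad|\nabla\rho|\simeq1,\qquad|\nabla^j\rho|\le C_j\rho^{1+\alpha-j}\quad(j\ge2). \tag{16}
$$
To construct it, take a $C^{1,\alpha}$ defining function for $\Omega_*$, positive inside. Glue its first-order Taylor polynomials at the centres of Whitney cubes with a Whitney partition of unity. Near its cube, each polynomial differs from the defining function by $O(d^{1+\alpha})$, and their gradients differ by $O(d^\alpha)$. This gives (16). Sets defined by $\rho$ are understood to lie in the collar.

Let $\gamma=\alpha/2$, let $r_0$ be small, and set
$$
U=\{\delta<\rho<2r_0\},\qquad U_0=\{2\delta<\rho<r_0\},
$$
$$
\Phi=G(\rho),\qquad G(\rho)=\frac s\delta\int_\delta^\rho\big(2+z^\gamma-(\delta/z)^\gamma\big)\,dz .
$$
On $U$ we have
$$
\frac s\delta\le G'\le\frac{3s}\delta,\qquad G''=\frac{\gamma s}\delta\,\mu,\qquad\text{where }\ \mu=\rho^{\gamma-1}+\delta^\gamma\rho^{-1-\gamma}.
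$$
The first term of $\mu$ dominates the curvature of the level sets. The second supplies convexity of size $1/\delta$ at the cutoff.

Take $\sigma=C_*s\delta^{-1}\rho^{\alpha-1}$, with $C_*$ so large that $G'|\nabla^2\rho|\le\sigma$. Then
$$
\nabla^2\Phi+\sigma\,\mathrm{Id}\ge G''\,\nabla\rho\otimes\nabla\rho,\qquad
\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\sigma\tau^2\ge\tau^2\big(G''|\nabla\rho|^2-2\sigma\big).
$$
Since $\sigma\le C\rho^\gamma G''$, condition (W1) holds for small $r_0$ with $q=c_*\mu$. Here $c_*>0$ is independent of $r_0,s,\delta$. Fix $r_0$ so small that also $q\ge q_0$.

Take $r=\rho$. We have $\mu\le2/\rho$, $|\nabla^2\Phi|\le CG''$ and $|\nabla^j\Phi|\le C_j\tau\rho^{1-j}$. With (16), these give (W2), with $B$ independent of $s$ and $\delta$. Moreover,
$$
\tau\simeq s/\delta,\qquad q\tau\rho^2\ge cs(\rho/\delta)^{1-\gamma}\ge cs,\qquad q\tau^3\ge cs^3\delta^{-3}.
$$
Thus (W3) holds for a fixed large $s\ge1$. So does (W4), with $\zeta_0=\eta_1(\rho/\delta)\big(1-\eta_1(\rho/r_0)\big)$.

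We now compare the two sides of (12). On $U_0$,
$$
e^{2\Phi}q^2\tau^4\ge c\,\delta^{-6}(\delta/\rho)^{2+2\gamma}e^{2(\rho/\delta-1)}\ge c'\delta^{-6}e^{\rho/\delta}.
$$
On $\{\delta<\rho\le2\delta\}$ we have $\Phi\le3s$, so
$$
e^{2\Phi}\tau^4[u]^2\le C\delta^{-6}\big(|u|^2+\delta^2|\nabla u|^2\big).
$$
The powers of $\delta$ match. With the compact set $Z=\Omega_*\setminus\{\rho<r_0\}$, estimate (12) therefore gives
$$
\iint_{I\times U_0}e^{2\theta}e^{\rho/\delta}|u|^2\le CE(\Omega)+e^{C\Lambda}\big(E(Z)+\mathcal R\big).
$$
Apply (15) with $A$ large. For $2\le R\le\Lambda$ we obtain
$$
E_0\big(\Omega_*\setminus\{\rho\le R\delta\}\big)\le Ce^{-R}E(\Omega)+e^{C\Lambda}\mathcal R, \tag{17}
$$
with $C$ independent of $R$.

For small $\epsilon>0$ and $v\in H^1(\Omega_*)$,
$$
\|v\|^2_{L^2(\Omega_*)}\le C\|v\|^2_{L^2(\Omega_*\setminus\{\rho\le\epsilon\})}+C\epsilon^2\|\nabla v\|^2_{L^2(\Omega_*)}.
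$$
Indeed, in each boundary chart a vertical translation of length $C\epsilon$ moves $\{\rho\le\epsilon\}$ into $\{\rho>\epsilon\}$, and one integrates $\nabla v$ along the translation.

Take $\epsilon=R\delta$, use (17), and sum over the finitely many domains $\Omega_*$:
$$
E_0(\Omega)\le Ce^{-R}\big(E_0(\Omega)+E_1(\Omega)\big)+CR^2E_1(\Omega)+e^{C\Lambda}\mathcal R .
$$
Fixing $R$ large proves (14) under (G1).

**Step 3: the case (G2).** Increase $b$ slightly, preserving (2), and let $\Gamma=\{x_1>b|x|\}$. For $z\in\Omega$, use orthonormal coordinates centred at $z$ and aligned with its cone. Because we narrowed the cone, for fixed $r_0<h/2$ all the sets
$$\overline\Gamma\cap\{r_0\le|x|\le2r_0\}$$
lie in one compact set $Z\subset\Omega$, independent of $z$.

We use the function of Li and Šverák [LS], with a corresponding multiplier:
$$
\varphi=x_1^\beta-b^\beta|x|^\beta,\qquad\sigma_0=\beta b^\beta|x|^{\beta-2}.
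$$
On $\overline\Gamma\cap\{|x|=1\}$ we have $\nabla^2\varphi+\sigma_0\mathrm{Id}\ge\beta(\beta-1)\,e_1\otimes e_1$, and
$$
\partial_1\varphi\ge\beta(1-b^\beta)b^{\beta-1},\qquad\sum_{j\ge2}(\partial_j\varphi)^2\le\beta^2b^{2\beta}(1-b^2).
$$
Consequently, on this set,
$$
\nabla^2\varphi(\nabla\varphi,\nabla\varphi)-\sigma_0|\nabla\varphi|^2\ge\beta^3b^{2\beta-2}\big\{(\beta-1-2b^\beta)(1-b^\beta)^2-2b^{\beta+2}(1-b^2)\big\}>0 .
$$
By homogeneity, (W1) and (W2) hold in $\Gamma\cap\{|x|<2r_0\}$ for
$$
\Phi=\Lambda\varphi,\qquad\sigma=\Lambda\sigma_0,\qquad r=|x|,\qquad q=c_*/|x|.
$$
Here $c_*$ is small, and then $r_0$ is fixed so small that $q\ge q_0$. Set
$$
U=\{x\in\Gamma:\varphi>\delta^\beta,\ |x|<2r_0\},\qquad U_0=\{x\in\Gamma:\varphi>2\delta^\beta,\ |x|<r_0\}.
$$
Let $s=\delta^{\beta-a}$, which tends to infinity as $\delta\to0$. On $U$ we have $|x|\ge\delta$, so
$$
\tau\simeq\Lambda|x|^{\beta-1}\ge s/\delta,\qquad q\tau r^2\ge cs,\qquad q\tau^3\ge c\min(\delta^{-3a},s^3\delta^{-4}).
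$$
Since $a>1$, condition (W3) holds for small $\delta$. So does (W4), with $\zeta_0=\eta_1(\Phi/s)\big(1-\eta_1(|x|/r_0)\big)$.

Let $\mathbb B_z$ be the ball of radius $\delta$ centred at $c_1\delta e_1$. For a fixed large $c_1$ and small $\delta$, it lies in $U_0$ and $\Phi\ge3s$ on it. On $U\setminus U_0$, either $\Phi\le2s$ or $x\in Z$. Hence (12) and (15) give, uniformly in $z$,
$$
E_0(\mathbb B_z)\le\big(\delta^{-C}e^{-2s}+e^{-\Lambda}\big)E(\Omega)+e^{C\Lambda}\mathcal R. \tag{18}
$$

For smooth $v$, averaging over the segments from $z$ to $\mathbb B_z$ gives
$$
|v(z)|\le C\delta^{-n/2}\|v\|_{L^2(\mathbb B_z)}+C\int_{\Omega\cap\{|x-z|<C\delta\}}\frac{|\nabla v(x)|}{|x-z|^{n-1}}\,dx .
$$
The kernel has $L^1$ norm $O(\delta)$. Young's inequality and the density of $C^\infty(\Omega)\cap H^1(\Omega)$ in $H^1(\Omega)$ yield
$$
E_0(\Omega)\le C\delta^{-n}\sup_zE_0(\mathbb B_z)+CE_1(\Omega).
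$$
Insert (18). The coefficient of $E(\Omega)$ tends to zero with $\delta$, and (14) follows. ∎

## 4. Proof of Theorem 1

Let $\varepsilon=\min(1/2,\kappa/(4C_0))$, and let $L\ge1$ be a constant chosen below. Consider an interval $I=(t_-,t_+)\subset(0,T')$ with midpoint $t_*$ and length $\ell=L\delta^{2-a}$, where $\delta\le\delta_0\le1$. Then $\Lambda=(L/\ell)^k$. The function
$$
\theta(t)=-\frac{\varepsilon(t-t_*)^2}{\delta^2\ell}
$$
satisfies (13). It also satisfies $|\theta'|\le\varepsilon\delta^{-2}$ on $I$, and $2\theta\le-\varepsilon L\Lambda/8$ outside $I_0$.

Multiply (6) by $\delta^2e^{2\theta}$ and integrate over $I$:
$$
\kappa E_1(\Omega)\le2\varepsilon E_0(\Omega)+e^{-\varepsilon L\Lambda/8}\|u(t_-)\|^2 .
$$
Insert this in (14). The resulting term in $E_0(\Omega)$ is absorbed, by the choice of $\varepsilon$.

By (6), $\kappa N^2\le\|u(t_-)\|^2$ and $\|u(t)\|$ is nonincreasing. Since $\theta\ge-1$ for $|t-t_*|\le\delta^2/2$, we have $E_0(\Omega)\ge e^{-2}\delta^2\|u(t_+)\|^2$. Therefore
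$$
\|u(t_+)\|^2\le e^{C_1\Lambda}\Big(\|u(t_-)\|\,\|u\|_{L^2(I\times\omega)}+e^{-\varepsilon L\Lambda/8}\|u(t_-)\|^2\Big),
$$
where $C_1$ is independent of $L$.

Choose $L=8(C_1+2)/\varepsilon$ and put $C_2=2C_1+1$. Young's inequality gives
$$
\|u(t_+)\|^2\le e^{C_2\Lambda}\|u\|^2_{L^2(I\times\omega)}+e^{-\Lambda}\|u(t_-)\|^2 . \tag{19}
$$
This holds for every subinterval of $(0,T')$ of length $\ell\le\ell_0:=L\delta_0^{2-a}$.

We finish with the telescoping argument of Miller [Mi]. Define $\varrho\in(0,1)$ by $\varrho^{-k}=1+1/C_2$, and put
$$
t_j=\varrho^j\min(T',\ell_0),\qquad\Lambda_j=\big(L/(t_j-t_{j+1})\big)^k .
$$
Then $C_2\Lambda_{j+1}=(C_2+1)\Lambda_j$, so (19) becomes
$$
e^{-C_2\Lambda_j}\|u(t_j)\|^2-e^{-C_2\Lambda_{j+1}}\|u(t_{j+1})\|^2\le\|u\|^2_{L^2((t_{j+1},t_j)\times\omega)} .
$$
Sum over $j\ge0$. Since $\|u(T')\|\le\|u(t_0)\|$ and $\Lambda_0\le C(T')^{-k}$, the theorem follows. ∎

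## 5. Controllability

**Proof of Theorem 2.** By (5) and Lions' theorem, the system and its adjoint are well posed in $C([0,T];H)\cap L^2(0,T;\mathcal V)$. After time reversal, the adjoint equation is
$$
\langle u',v\rangle+\mathfrak b(T-t;v,u)=0\qquad(v\in\mathcal V).
$$
Taking $v=u$ gives (4). Taking $v\in\mathcal D$ and using de Rham's theorem gives
$$
\partial_tu-\nu\Delta u+\nabla p=\bar y\cdot\nabla u+\sum_j\bar y_j\nabla u_j,
$$
with $\bar y$ evaluated at time $T-t$.

Under (A), this is (3) with $V=0$ and $|F|\le CM|\nabla u|$. Under (B), write
$$\sum_j\bar y_j\nabla u_j=\nabla(\bar y\cdot u)-\sum_ju_j\nabla\bar y_j$$
and absorb the gradient into the pressure. This gives (3) with $V=-\bar y$ and $|F|\le CM|u|$.

Theorem 1 applies in both cases. By the standard duality argument, the observability constant of the adjoint system bounds the cost. ∎

**Proof of Theorem 3.** We use a time iteration; see [Ma] for this family of methods.

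Rescale velocities by $y\mapsto\nu^{-1}y(t/\nu)$. The viscosity becomes $1$, the time horizon becomes $T'=\nu T$, and $\|\bar y\|_\infty\le M/\nu$. Powers of $1/\nu$ are harmless, because every subinterval has length $\ell\le\nu$. The difference $w=y-\bar y$ must solve
$$
\partial_tw-\Delta w+\operatorname{div}(\bar y\otimes w+w\otimes\bar y)+\nabla p=1_\omega f+\operatorname{div}S \tag{20}
$$
with $S=-w\otimes w$.

*Linear estimate.* Let $\mathcal A$ be the positive self-adjoint operator on $H$ defined by the form $\|\nabla v\|^2$ on $\mathcal V$. Put $Y=D(\mathcal A^{3/8})=[H,\mathcal V]_{3/4}$. Since $\mathcal V\subset H^1_0\subset L^6$, interpolation gives $Y\subset L^4$, with no regularity required of $\Omega$. The spectral theorem gives
$$
\|e^{-t\mathcal A}\|_{H\to Y}\le Ct^{-3/8},\qquad\|e^{-t\mathcal A}\|_{\mathcal V'\to Y}\le Ct^{-7/8}.
$$
The first bound is square integrable near $0$, and the second is integrable.

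Let $I\subset(0,T')$ have length $\ell$, and let $\mathcal X=C(\overline I;Y)\cap L^2(I;\mathcal V)$. Note that $\ell\|\bar y\|_\infty^2\le M^2/\ell$. For prescribed $f$, $S$ and initial value $w_0$, the energy estimate bounds the solution of (20) in $L^\infty H\cap L^2\mathcal V$, with a factor $e^{C/\ell}$. In particular it bounds $\bar y\otimes w$ in $L^\infty L^2$. Duhamel's formula then gives
$$
\|w\|_{\mathcal X}\le e^{C/\ell}\big(\|w_0\|_Y+\|f\|+\|S\|_{L^\infty L^2}\big). \tag{21}
$$

*One control step.* Let $f$ be the null control on $I$ given by Theorem 2, and let $z$ be the corresponding linear solution. Write the nonlinear equation as $w=z+\mathcal B(w,w)$. By (21) and $Y\subset L^4$, the bilinear map $\mathcal B$ has norm at most $e^{C/\ell}$ on $\mathcal X$. Also, $z$ vanishes at the right endpoint of $I$.

The contraction principle now gives a constant $\Theta(\ell)=\exp(C_3\ell^{-k})$ with the following property. If $\Theta(\ell)\|w_0\|_Y\le1$, there is a controlled nonlinear solution on $I$ with
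$$
\|f\|+\|w\|_{\mathcal X}\le\Theta(\ell)\|w_0\|_Y,\qquad\|w(\sup I)\|_Y\le\Theta(\ell)\|w_0\|_Y^2. \tag{22}
$$

*Iteration.* On $(0,T'/2)$, take $f=0$ and a weak solution of the nonlinear equation (20) obtained by Galerkin's method. Its energy inequality provides $t_*\in(0,T'/2)$ with
$$\|w(t_*)\|_Y\le e^{C/T'}\|w(0)\|.$$
Keep this solution up to time $t_*$. Divide $(t_*,T')$ into consecutive intervals $I_j$, $j\ge0$, whose lengths decrease with ratio $(2/3)^{1/k}$. Then $|I_0|\simeq T'$, and $\Theta_j=\Theta(|I_j|)$ satisfies $\Theta_{j+1}=\Theta_j^{3/2}$.

Apply (22) successively, and put $e_j=\Theta_j^2\|w(\inf I_j)\|_Y$. The smallness assumption gives $e_0\le1/2$, and (22) gives $e_{j+1}\le e_j^2$. So every step is allowed, and $e_j\le2^{-j}e_0$.

The concatenated solution lies in $L^2\mathcal V\cap C_wH$ and tends to zero in $Y$ as $t\to T'$. Its control has norm at most
$$2e_0\le\exp\big(C(T')^{-k}\big)\|w(0)\|.$$
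Undoing the scaling completes the proof. ∎

## 6. Sharpness

**The order $1/(\nu T)$ is optimal.** We adapt the usual heat-kernel argument. Take $\bar y=0$ and no-slip conditions, and suppose there is a point $x_0\in\Omega\setminus\overline\omega$. Rescale time so that the viscosity is $1$ and the horizon is $T'=\nu T$.

Let $\chi\in C_c^\infty(\Omega\setminus\overline\omega)$ equal $1$ near $x_0$, let $g$ be the heat kernel, and set
$$
v=(\partial_2,-\partial_1,0,\dots,0)\big(\chi(x)\,g(t+T',x-x_0)\big).
$$
This field is divergence-free and vanishes on $\omega$ and near $\partial\Omega$. On $(0,T')$ it satisfies $\|(\partial_t-\Delta)v\|\le Ce^{-c/T'}$. For small $T'$ we also have $\|v(T')\|\ge2$.

The Stokes solution with $u(0)=v(0)$ therefore satisfies
$$\|u(T')\|\ge1,\qquad\sup_{t\le T'}\|u(t)\|_{L^2(\omega)}\le Ce^{-c/T'}.$$
By duality, the cost is at least $e^{c'/(\nu T)}$ when $\nu T$ is small.

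**Theorem 1 needs a restriction on corners.** Let
$$\Omega=\{z\in\mathbb C:0<|z|<1,\ |\arg z|<\vartheta/2\},\qquad\vartheta<\pi/2,$$
and let $\omega\Subset\Omega$. Fix $m\in(2,\pi/\vartheta)$. For $j\ge1$, put
$$
g_j(z)=e^{-(jz)^m},\qquad u_j=e^{-Aj^2t}(\operatorname{Re}g_j,-\operatorname{Im}g_j).
$$
These are potential flows, so they solve (3) with $V=F=0$. Scaling gives $\|g_j\|\simeq1/j$ and $\|g_j'\|\le C$. Hence (4) holds for a fixed large $A$. However,
$$
\|u_j(T)\|\ge cj^{-1}e^{-Aj^2T},\qquad\|u_j\|_{L^2((0,T)\times\omega)}\le Ce^{-cj^m}.
$$
So no observability inequality holds for this class of solutions, at any time $T$. These flows do not satisfy the no-slip condition, and the example does not decide no-slip controllability in such sectors.
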